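\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Lap}{\Delta_p^H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2em}
\title{\bfseries A monotonicity formula and isolated singularities\\ for anisotropic Lane--Emden equations}
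\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be any smooth elliptic integrand that is positively homogeneous of
degree $p\in(1,n)$. We classify the isolated singularities of nonnegative weak
solutions of
\[
 -\diver\bigl(\nabla L(\nabla u)\bigr)=u^q,\qquad
 \frac{n(p-1)}{n-p}<q\le\frac{np}{n-p}-1 .
\]
A nonremovable singularity is asymptotic, with a power rate, to an explicit
homogeneous solution below the Sobolev exponent, and to a single Fowler
solution at that exponent. The theorems of Gidas--Spruck and
Caffarelli--Gidas--Spruck therefore hold for operators with no rotation or
reflection invariance. The proof rests on a monotonicity formula for the level
sets of $u$, which is new even for the $p$-Laplacian. The same formula
classifies the metrics of constant scalar curvature conformal to the product of
a circle and a positive Einstein manifold.
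\end{abstract}

\section{Introduction}
This paper concerns the behavior at the origin of nonnegative solutions of
\begin{equation}\label{eq:main}
 -\Lap u=u^q\quad\text{in }B_1\setminus\{0\},\qquad
 \Lap u=\diver\bigl(\nabla L(\nabla u)\bigr),
\end{equation}
where $B_1\subset\R^n$ is the Euclidean unit ball, $1<p<n$, and
\begin{equation}\label{eq:range}
 \frac{n(p-1)}{n-p}<q\le p^*-1,\qquad p^*=\frac{np}{n-p}.
\end{equation}
Our only assumptions on the integrand are
\begin{equation}\label{eq:L}
 L\in C^\infty(\R^n\setminus\{0\}),\qquad L(t\xi)=t^pL(\xi),\qquad
 D^2L(\xi)>0\qquad(t\ge0,\ \xi\ne0).
\end{equation}
In particular, $L$ need not be even. We write $L(\xi)=H(-\xi)^p/p$ and define
the dual gauge and the Wulff balls by
\[
 \|x\|=\max\{x\cdot\xi:H(\xi)=1\},\qquad W_r(z)=\{x:\|x-z\|<r\},\qquad W_r=W_r(0).
\]
The operator $\Lap$ is the anisotropic, or Finsler, $p$-Laplacian. On decreasing
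functions of $\|x\|$ it acts as the radial $p$-Laplacian. Hence
\eqref{eq:main} has the solution
\begin{equation}\label{eq:profile}
 K\|x\|^{-\alpha},\qquad \alpha=\frac p{q+1-p},\qquad
 K=\bigl[\alpha^{p-1}(n-\alpha q)\bigr]^{\frac1{q+1-p}} .
\end{equation}
When $q=p^*-1$, it belongs to the family of \emph{Fowler solutions}. These are
the solutions of the form $\|x\|^{-\alpha}y(-\log\|x\|)$ with $y$ positive and
either periodic or constant. We prove that no other singular behavior occurs.

For the Laplacian, the subcritical case is the theorem of
Gidas--Spruck~\cite{GS}. It combines a monotone energy on the cylinder with a
rigidity theorem on the sphere. The critical case is due to
Caffarelli--Gidas--Spruck~\cite{CGS}, who used the Kelvin transform and moving
planes. Korevaar--Mazzeo--Pacard--Schoen~\cite{KMPS} later simplified the proof
and refined the expansion.

Serrin~\cite{Serrin} developed the local theory of quasilinear equations under
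structure conditions that involve no symmetry. Precise asymptotics in the range
\eqref{eq:range} came much later, even for the $p$-Laplacian.
Guedda--V\'eron~\cite{GV88} treated radial solutions, and Serrin--Zou~\cite{SZ}
proved the upper bound $u\le C|x|^{-\alpha}$ for $q<p^*-1$. The nonradial
classification was obtained recently by Xu and Yang~\cite{XY} for $q<p^*-1$ and
by Yang~\cite{Yang} for $q=p^*-1$. Both papers use continuous Steiner
symmetrization in the sense of Brock~\cite{Brock}. See also~\cite{EMSV} for
solutions in the punctured space and~\cite{XYSerrin} for the lower endpoint of
\eqref{eq:range}.

Moving planes and Steiner symmetrization require invariance under reflections,
which a general integrand does not have. In the anisotropic setting, integral
identities have instead been applied to solutions without singularities.
Ciraolo--Figalli--Roncoroni~\cite{CFR} classified the entire critical solutions
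of finite energy; for Liouville and classification theorems without that
assumption, see Chen--Dai--Gui--Luo~\cite{CDGL} and Le~\cite{Le}.
Dipierro--Poggesi--Valdinoci~\cite{DPV} proved symmetry of bounded solutions in
Wulff balls for certain nonlinearities, by the isoperimetric method of
Lions~\cite{Lions}. To our knowledge, isolated singularities in the range
\eqref{eq:range} have not been classified for any gauge that is not
Euclidean up to a linear map, even when $p=2$.

By a \emph{weak solution} of \eqref{eq:main} we mean a function
$u\in W^{1,p}_\loc(B_1\setminus\{0\})$ that satisfies the equation in the sense
of distributions. The origin is \emph{removable} if $u$ is the restriction of a
locally bounded weak solution in $B_1$. We assume \eqref{eq:range} and
\eqref{eq:L} throughout.

\begin{theorem}\label{thm:main}
Let $u\ge0$ be a weak solution of \eqref{eq:main}. Then either the origin is
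removable, or there are $\gamma>0$ and a solution $U_*$ such that
\begin{equation}\label{eq:rate}
 |u(x)-U_*(x)|+|x|\,|\nabla u(x)-\nabla U_*(x)|=O\bigl(|x|^{\gamma-\alpha}\bigr)
 \qquad\text{as }x\to0,
\end{equation}
where
\begin{enumerate}
\item $U_*=K\|x\|^{-\alpha}$ if $q<p^*-1$;
\item $U_*$ is a Fowler solution if $q=p^*-1$.
\end{enumerate}
\end{theorem}

For $L=|\xi|^p/p$ this gives a common proof of the classifications
in~\cite{XY,Yang}. We make no claim for $q>p^*-1$.

The main difficulty is to prove that blow-up limits depend only on $\|x\|$.
Reflections are unavailable, and Xu and Yang~\cite{XY} observed that, already
for the $p$-Laplacian with $p\ne2$, the derivative of the energy on the
cylinder has no definite sign. We construct a monotone quantity of a different
kind, whose parameter is the level of $u$ rather than the radius. Set
\begin{equation}\label{eq:parameters}
\begin{gathered}
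 p'=\frac p{p-1},\qquad b=\frac{n-p}{p-1},\qquad \theta=\frac{n(p-1)}{p(n-1)},\\
 \beta=n-\alpha q=(p-1)(b-\alpha),\qquad \delta=p(\alpha+1)-n=\alpha-\beta .
\end{gathered}
\end{equation}
Then $0<\theta<1$, $\beta>0$ and $\delta\ge0$, with $\delta=0$ exactly when
$q=p^*-1$. Let $\Omega_s=\{u>s\}$. For almost every $x\in\Omega_s$, the largest
Wulff ball in $\Omega_s$ with center $x$ touches $\partial\Omega_s$ at a single
point $\pi_s(x)$. Define
\begin{gather}
 Z_s(x)=\frac\beta\alpha\,\frac{H\bigl(-\nabla u(\pi_s(x))\bigr)^p}{s^{q+1}},\notag\\
 \cM(s)=s^{n/\alpha}\int_{\Omega_s}\Bigl[Z_s+\frac{(n-1)\delta}{n\beta}Z_s^\theta
 -\frac bn\Bigl(\frac{u^q}{s^q}-1\Bigr)\Bigr]\dd x. \label{eq:M}
\end{gather}
The normalization is such that $Z_s\equiv1$ for the solution \eqref{eq:profile}.

\begin{theorem}\label{thm:monotone}
Let $u\ge0$ be a weak solution of \eqref{eq:main} with a nonremovable
singularity, restricted to $B_{1/2}$. Then, in the sense of distributions for
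$s>\max_{\partial B_{1/2}}u$,
\[
 -s\,\cM'(s)\ge\frac\delta\alpha\,s^{n/\alpha}
 \int_{\Omega_s}(Z_s-1)\bigl(1-Z_s^{\theta-1}\bigr)\dd x\ge0 .
\]
\end{theorem}

To prove this, we fix the center $x$ and follow the gradient at $\pi_s(x)$ as
the ball grows. It satisfies the radial equation as an inequality, with the
anisotropic mean curvature of the level set in place of $(n-1)/r$. We then
average over all centers and estimate the curvature by the Montiel--Ros proof
of the Heintze--Karcher inequality~\cite{HK,MR}, in the anisotropic form of
He--Li--Ma--Ge~\cite{HLMG}. The loss in this step is a second dissipation term,
which forces the level sets of a blow-up limit to be Wulff spheres.

The second difficulty is to obtain the bounds $c\le|x|^\alpha u\le C$ at the
critical exponent without moving spheres. We use a Harnack inequality of Schoen
type together with the Pohozaev invariant, whose role in this question goes back
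to~\cite{ChenLin,KMPS}. Harnack inequalities of this type for the critical
$p$-Laplace equation and its anisotropic version are due to Zhang~\cite{Zhang}
and Le~\cite{Le}. We include a short proof of the gradient form that we need.

The monotonicity formula also gives global results.

\begin{theorem}\label{thm:global}
\begin{enumerate}
\item If $q=p^*-1$, every positive weak solution of $-\Lap U=U^q$ in
$\R^n\setminus\{0\}$ with a nonremovable singularity at the origin is a Fowler
solution.
\item Let $(\Sigma,g)$ be a closed connected Riemannian manifold of dimension
$n-1\ge2$ with $\Ric\ge(n-2)g$. Let $U$ be a weak solution of $-\Delta_pU=U^q$ on
the cone $\bigl((0,\infty)\times\Sigma,\ \mathrm dr^2+r^2g\bigr)$ with
$0<c\le r^\alpha U\le C$. Then $U$ depends only on $r$.
\item If moreover $\Ric=(n-2)g$, then every metric of constant scalar curvature
conformal to a Riemannian product $S^1\times\Sigma$ has a conformal factor that
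depends only on the circle variable.
\end{enumerate}
\end{theorem}

For the round sphere, (iii) follows from~\cite{CGS}; see Schoen~\cite{Schoen}.
For Einstein $\Sigma$, Petean~\cite{Petean} computed the Yamabe constant of
$\R\times\Sigma$ by symmetrization. Part (iii) requires no minimizing property.

Section~\ref{sec:prelim} lists the standard tools. Section~\ref{sec:removability}
shows that nonremovable singularities satisfy two-sided bounds. The
monotonicity formula is proved in Section~\ref{sec:monotone}. In
Section~\ref{sec:rigidity} we classify the blow-up limits and prove
Theorems~\ref{thm:main} and~\ref{thm:global}. The value of a constant $C$ may
differ between formulas.

\section{Preliminaries}\label{sec:prelim}
Put $A=\nabla(H^p/p)$, so that $-\Lap u=\diver A(-\nabla u)$. By \eqref{eq:L},
the body $W_1$ is smooth with positive curvature, $x\cdot\xi\le\|x\|H(\xi)$, and
the gradients of $H$ and $\|\cdot\|$ are mutually inverse maps between $\{H=1\}$
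and $\partial W_1$. We call a function \emph{radial} if it depends only on
$\|x\|$. If $U$ is a decreasing function of $r=\|x-z\|$, then
\[
 A(-\nabla U)=|U'|^{p-1}\frac{x-z}r,\qquad
 -\Lap U=r^{1-n}\bigl(r^{n-1}|U'|^{p-1}\bigr)' .
\]
We call $G$ \emph{$H$-harmonic} if $\Lap G=0$. An example is $\|x-z\|^{-b}$.

Nonnegative weak solutions of $-\Lap u=u^q$ are locally bounded. This follows
from~\cite[Theorem~1]{Serrin}, preceded at the critical exponent by the
Brezis--Kato iteration as in~\cite{GV89}. Bounded solutions with bounded
right-hand side satisfy interior $C^{1,\eta}$ estimates~\cite{DB,Tolksdorf}.
Harnack's inequality holds where $u^{q+1-p}$ is bounded, and nonnegative
supersolutions satisfy the weak Harnack inequality~\cite{Serrin,Trudinger}.
None of these results requires $L$ to be even.

We may therefore assume $u>0$. Then $u$ is smooth where $\nabla u\ne0$, and it
has no local minimum. Comparison with multiples of $\|x-z\|^{-b}-r^{-b}$ gives
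Hopf's lemma: if $u>u(y)$ in $W_r(z)$ and $y\in\partial W_r(z)$, then
$\nabla u(y)\ne0$. A positive solution in $B_{8R}(z)$ also satisfies
\begin{equation}\label{eq:mass}
 \int_{B_R(z)}u^q\dd x\le\frac CR\int_{B_{3R/2}(z)}|\nabla u|^{p-1}\dd x
 \le CR^{n-p}\Bigl(\inf_{B_{2R}(z)}u\Bigr)^{p-1}.
\end{equation}
The second inequality is the usual combination of H\"older's inequality, the
Caccioppoli estimate for $u^{-1-\epsilon}|\nabla u|^p$ with small $\epsilon>0$,
and the weak Harnack inequality.

Let $u\ge0$ be a supersolution outside a closed countable set $F$. Since $p<n$,
the set $F$ has zero $p$-capacity. Testing with $(k-u)_+\chi^p$ for cutoff
functions $\chi$ shows that $\min\{u,k\}$ is a $W^{1,p}_\loc$ supersolution
across $F$. Thus $F$ can be ignored when we compare $u$ from below with a
bounded $H$-harmonic function. In particular, if
$\overline W_{2r_0}\subset B_1$ and $m(r)=\min_{\|x\|=r}u$, a positive solution
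of \eqref{eq:main} satisfies
\begin{equation}\label{eq:m}
 (1-2^{-b})(r/\rho)^b\,m(r)\le m(\rho)\le m(r)\qquad(0<r<\rho\le r_0).
\end{equation}
For a solution in $\R^n\setminus\{0\}$ there is no restriction on $\rho$.

The equation is invariant under $u_r(x)=r^\alpha u(rx)$. If
$u\le C|x|^{-\alpha}$, these rescalings are precompact in
$C^1_\loc(\R^n\setminus\{0\})$, and
\begin{equation}\label{eq:gradient}
 |\nabla u(x)|\le C|x|^{-\alpha-1}.
\end{equation}
In that case the flux of $A(-\nabla u)$ through $\partial B_r$ is $O(r^\beta)$,
so the equation has no point mass at the origin. When no upper bound is known,
we use the standard selection of points; compare~\cite{PQS}.

\begin{lemma}\label{lem:selection}
Let $u_j$ be positive solutions in $B_{3\rho}(z)$ with
$\sup_{B_\rho(z)}u_j\to\infty$. Then the equation has a positive solution in
$\R^n$. If $\delta=0$, then
$\liminf_j\int_{B_{2\rho}(z)}u_j^{q+1}\dd x\ge\varepsilon_0$, where
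$\varepsilon_0>0$ depends only on $L$.
\end{lemma}

\begin{proof}
Let $x_j$ maximize $(2\rho-|x-z|)^\alpha u_j(x)$ in $B_{2\rho}(z)$, and put
$\lambda_j=u_j(x_j)^{-1/\alpha}$. The solutions
$\lambda_j^\alpha u_j(x_j+\lambda_j\,\cdot)$ equal $1$ at the origin. They are
bounded by $2^\alpha$ on the balls of radius
$(2\rho-|x_j-z|)/(2\lambda_j)\to\infty$. Both assertions follow from the
interior estimates, since $\int u^{q+1}$ is scale invariant when $\delta=0$.
\end{proof}

Finally, let $u$ be a positive $C^1$ solution of $-\Lap u=\lambda u^q$ with
$\lambda\ge0$. The continuous tensor
\[
 T_{ij}=\Bigl(L(\nabla u)-\lambda\frac{u^{q+1}}{q+1}\Bigr)\delta_{ij}
 -\partial_iu\,\partial_jL(\nabla u)
\]
satisfies $\partial_jT_{ij}=0$ in the sense of distributions~\cite{DMS}. If
$\delta=0$, it follows that
\[
 Y_z=\bigl(\alpha u+(x-z)\cdot\nabla u\bigr)\nabla L(\nabla u)
 -\Bigl(L(\nabla u)-\lambda\frac{u^{q+1}}{q+1}\Bigr)(x-z)
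\]
is divergence free. Its flux through small spheres around $z$ is the
\emph{Pohozaev invariant} $\cP_z(u)$. It vanishes if $u$ is a solution near
$z$, and $\cP_0(u_r)=\cP_0(u)$. For a decreasing radial solution,
\begin{equation}\label{eq:radialP}
 \cP_0(U)=n|W_1|\,r^{n-1}\Bigl[|U'|^{p-1}\Bigl(\frac{r|U'|}{p'}-\alpha U\Bigr)
 +\lambda\frac{rU^{q+1}}{q+1}\Bigr].
\end{equation}

\section{Removability of the singularity}\label{sec:removability}
The aim of this section is Proposition~\ref{prop:two-sided}. Our first lemma
adapts the two-power barrier of~\cite[Lemma~3.1]{XY}.

\begin{lemma}\label{lem:small}
There is $\varepsilon_*>0$ such that the origin is removable for every positive
solution with $u\le\varepsilon_*\|x\|^{-\alpha}$ near the origin.
\end{lemma}

\begin{proof}
Fix $0<\gamma_1<(n-p)/p\le\alpha<\gamma_2<b$. For $\epsilon>0$ let
$w=r^{-\gamma_1}+\epsilon r^{-\gamma_2}$, where $r=\|x\|$. Then
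\[
 -\Lap w\ge(p-1)(b-\gamma_2)\frac{|w'|^{p-1}}r\ge c_*r^{-p}w^{p-1},
 \qquad c_*=(p-1)(b-\gamma_2)\gamma_1^{p-1}.
\]
Choose $\varepsilon_*^{q+1-p}<c_*$. Suppose that $u/w$ has a local maximum $t$
at a point near the origin. There $\nabla u=t\nabla w\ne0$ and $D^2u\le tD^2w$,
so $u^q\ge c_*r^{-p}u^{p-1}$. This contradicts the hypothesis. Since $u/w\to0$
at the origin, we get $u\le Cw$ in a fixed punctured ball, with $C$ independent
of $\epsilon$. Hence $u\le Cr^{-\gamma_1}$, and
$|\nabla u|\le Cr^{-\gamma_1-1}$ by scaling. Thus $u$ is a $W^{1,p}$ solution
across the origin, and $u^{q+1-p}\in L^t$ near the origin for some $t>n/p$. By
\cite[Theorem~1]{Serrin}, $u$ is bounded there.
\end{proof}

Next we regard $q$ as the critical exponent of the dimension $N=n+\delta$. If
$-\Lap u=\lambda u^q$, then $v=u^{-1/\alpha}$ satisfies
\begin{equation}\label{eq:v}
 \diver A(\nabla v)=P,\qquad
 P:=\frac1v\Bigl(\frac N{p'}H(\nabla v)^p+c\Bigr),\qquad c=\alpha^{1-p}\lambda\ge0 .
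\end{equation}
The function $P$ and the identity \eqref{eq:bochner} below are forms of the
Obata identity used in~\cite{GS,SZ,CFR}.

\begin{lemma}\label{lem:P}
Let $v>0$ be a $C^1$ solution of \eqref{eq:v} in a domain $D$. If $P$ attains a
positive maximum $P_0$ in $D$, then $N=n$, $P$ is constant, and for some
$z\in\R^n$ the function $v$ coincides in $D$ with
\[
 v_z(x)=\frac c{P_0}+\frac1{p'}\Bigl(\frac{P_0}N\Bigr)^{\frac1{p-1}}\|x-z\|^{p'} .
\]
\end{lemma}

\begin{proof}
We have $A(\nabla v_z)=P_0(x-z)/N$, and the expression $P$ formed with $v_z$
equals $P_0$.

We first find a maximum point with $\nabla v\ne0$. Suppose that $z$ is a maximum
point with $\nabla v(z)=0$. Then $v(z)=c/P_0$, and $P\le P_0$ reads
$\frac N{p'}H(\nabla v)^p\le P_0(v-v(z))$. Integrating along rays from $z$ gives
$v\le v_z$ near $z$. Put $u=v^{-\alpha}$ and $u_z=v_z^{-\alpha}$. Since
$\diver A(\nabla v_z)\le P_0$, we have near $z$
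\[
 -\Lap u_z\le\lambda u_z^q\le\lambda u^q=-\Lap u .
\]
If $u>u_z$ on a small sphere around $z$, the comparison principle would give
$u(z)>u_z(z)$, which is false. Hence $v$ touches $v_z$ at a point other than
$z$. At that point $\nabla v=\nabla v_z\ne0$ and $P=P_0$.

Where $\nabla v\ne0$, set $X=A(\nabla v)$, $\mathcal A=DA(\nabla v)$ and
$E=DX=\mathcal AD^2v$. The matrix $E$ is diagonalizable with real eigenvalues,
and $\tr E=P$. Differentiating the formula for $vP$ and using
$\mathcal A\nabla v=(p-1)X$, we find
\[
 v\mathcal A\nabla P=(p-1)(NEX-PX).
\]
Since $\diver(EX)=X\cdot\nabla P+\tr E^2$, it follows that
\begin{equation}\label{eq:bochner}
 \frac1{p-1}\diver(v\mathcal A\nabla P)-(N-1)X\cdot\nabla P
 =N\tr E^2-P^2\ge\Bigl(\frac Nn-1\Bigr)P^2\ge0 .
\end{equation}
By the strong maximum principle, $P=P_0$ near any maximum point with
$\nabla v\ne0$. Equality in \eqref{eq:bochner} then gives $N=n$ and
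$E=(P_0/n)I$. Thus $v=v_z$ near that point, for some $z$. The same argument shows
that the set of points near which $v=v_z$ is closed in $D\setminus\{z\}$. Since
$D\setminus\{z\}$ is connected, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:harnack}
There is $C=C(L,q)$ such that every positive $C^1$ solution of \eqref{eq:v} in
$B_R(x_0)$ satisfies
\begin{equation}\label{eq:Pbound}
 P(x_0)\le CR^{-p}\sup_{B_R(x_0)}v^{p-1}.
\end{equation}
In particular, every positive solution of $-\Lap u=u^q$ in $B_R(x_0)$ satisfies
\begin{equation}\label{eq:harnack}
 u(x_0)\Bigl(\inf_{B_R(x_0)}u\Bigr)^{p-1}\le CR^{-p\alpha}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $v$ is defined near the closed ball. Put
$a=N^{-1/(p-1)}/p'$ and fix $\Lambda$ with $\Lambda a^{1/p'}\|y\|\ge2|y|$ for
all $y$. Let $d(x)=R-|x-x_0|$ and
\[
 Q=d\,P^{1/p}+\Lambda v^{1/p'} .
\]
To prove \eqref{eq:Pbound}, it suffices to show that $dP^{1/p}\le Cv^{1/p'}$ at
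every maximum point of $Q$ in the closed ball.

If this fails, there are solutions $v_j$ and maximum points $x_j$ such that
\[
 \ell_j=v_j(x_j)^{1/p'}P_j(x_j)^{-1/p},\qquad D_j=d_j(x_j)/\ell_j\longrightarrow\infty .
\]
Replace $v_j$ by $v_j(x_j+\ell_j\,\cdot)/v_j(x_j)$. This function solves
\eqref{eq:v} with a new constant $c_j$, and now $v_j(0)=P_j(0)=1$. In particular
$c_j\le1$. The maximality of $Q$ becomes
\begin{equation}\label{eq:Qmax}
 (D_j-|y|)P_j(y)^{1/p}+\Lambda v_j(y)^{1/p'}\le D_j+\Lambda\qquad(|y|<D_j).
\end{equation}
Thus $P_j\le1+o(1)$ locally uniformly, and the functions $v_j^{1/p'}$ are
locally uniformly Lipschitz. Along a subsequence, $c_j\to c_\infty$ and
$v_j\to v_\infty$ locally uniformly, and in $C^1_\loc$ where $v_\infty>0$.

On the component of $\{v_\infty>0\}$ containing the origin, we have
$P_\infty\le1=P_\infty(0)$. Lemma~\ref{lem:P} gives
$v_\infty=c_\infty+a\|y-z\|^{p'}$ there. The only possible boundary point of
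this component is $z$, so the formula holds in $\R^n$.

Fix $\rho>0$. By Lemma~\ref{lem:P} applied to $v_j$ in $B_\rho$, there is
$y_j\in\partial B_\rho$ with $P_j(y_j)\ge1$. Then \eqref{eq:Qmax} gives
$\Lambda v_j(y_j)^{1/p'}\le\rho+\Lambda$. In the limit,
$2(\rho-|z|)\le\rho+\Lambda$, which is false for large $\rho$. This proves
\eqref{eq:Pbound}. Since $P\ge c/v$, it implies \eqref{eq:harnack}.
\end{proof}

Let $\delta>0$. A positive solution in $\R^n$ satisfies
$\inf_{B_R}u\ge cR^{-b}$ for large $R$, by \eqref{eq:m}. Then \eqref{eq:harnack}
gives $u(0)\le CR^{-\delta}$. Hence no such solution exists, and
Lemma~\ref{lem:selection} shows that every solution of \eqref{eq:main} satisfies
\begin{equation}\label{eq:upper}
 u(x)\le C|x|^{-\alpha}\qquad(0<|x|<1/2)\qquad\text{if }\delta>0 .
\end{equation}
The critical case needs two more lemmas. The expansion in the first one follows
the method of Kichenassamy--V\'eron~\cite{KV}.

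\begin{lemma}\label{lem:pole}
Let $\delta=0$, let $F\subset\R^n$ be closed and countable, and let $G>0$ be
$H$-harmonic in $\R^n\setminus F$. Suppose that $z$ is an isolated point of $F$,
that $G$ is unbounded near $z$, and that $\cP_z(G)=0$. Then $G=k\|x-z\|^{-b}$ for
some $k>0$.
\end{lemma}

\begin{proof}
Take $z=0$, and put $g=\|x\|^{-b}$ and $k(r)=\min_{\partial W_r}G/g$ for small
$r$. Comparison in the exterior of $W_r$ gives $G\ge k(r)g$ there. Hence $k(r)$
decreases to a limit $k$ as $r\downarrow0$, and $G\ge kg$. If $k=0$, Harnack's
inequality gives $G=o(g)$, and comparison with $C+\epsilon g$ shows that $G$ is
bounded near the origin. Thus $k>0$.

Since $\nabla g\ne0$, an $H$-harmonic function that touches $kg$ from above
coincides with it, by the linear strong maximum principle. Every limit of
$r^bG(r\,\cdot)$ touches $kg$ in this way. Hence $r^bG(r\,\cdot)\to kg$ in
$C^1_\loc(\R^n\setminus\{0\})$.

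Suppose that $w=G-kg$ is not identically zero. Then $w>0$. For small $r$,
comparison with the functions $(k\pm\epsilon)g+\text{const}$ gives
\[
 \min_{\partial W_r}w\le w\le\max_{\partial W_r}w\qquad\text{in }W_r\setminus\{0\}.
\]
So $w$ is bounded near the origin, and $\min_{\partial W_r}w$ increases to some
$w_0>0$ as $r\downarrow0$. On compact annuli, the functions $w(r\,\cdot)$ solve
linear equations in divergence form with uniformly elliptic and uniformly
H\"older coefficients. Each of their $C^1_\loc$ limits has minimum $w_0$ on every
sphere $\partial W_\rho$, and is therefore constant. Hence $w\to w_0$ and
$|x||\nabla w|\to0$ at the origin.

It follows that the fields $Y_0$ of $G$ and of $kg+w_0$ differ by
$o(|x|^{1-n})$. Since $b=p'\alpha$, formula \eqref{eq:radialP} gives
$\cP_0(G)=-n|W_1|\alpha w_0(kb)^{p-1}<0$, a contradiction.
\end{proof}

From now on we write $\mu(r)=r^\alpha m(r)$.

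\begin{lemma}\label{lem:neck}
Let $\delta=0$ and let $u$ be a positive solution of \eqref{eq:main}. Suppose
that $r_j\to0$ and $\mu(r_j)\to0$. Then $\cP_0(u)=0$, and along a subsequence
\[
 \bigl(u(r_j\,\cdot)/m(r_j)\bigr)^{-1/\alpha}\longrightarrow G^{-1/\alpha}
 \quad\text{locally uniformly in }\R^n\setminus\{0\},
\]
where either $G\equiv1$ or $G=k\|x-z\|^{-b}$ with $k>0$ and $z\in\R^n$. The same
holds for $r_j\to\infty$ if $u$ is a solution in $\R^n\setminus\{0\}$.
\end{lemma}

\begin{proof}
Put $\mu_j=\mu(r_j)$, $u_j=u_{r_j}$ and $G_j=u_j/\mu_j$. Then
$-\Lap G_j=\mu_j^{q+1-p}G_j^q$. By \eqref{eq:m}, the functions
$v_j=G_j^{-1/\alpha}$ are locally uniformly bounded in $\R^n\setminus\{0\}$. By
\eqref{eq:Pbound}, they are locally uniformly Lipschitz there. A subsequence
converges to a function $v_\infty$ with $\max_{\partial W_1}v_\infty=1$. Outside
$F=\{0\}\cup\{v_\infty=0\}$, the functions $G_j$ converge in $C^1_\loc$ to the
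$H$-harmonic function $G=v_\infty^{-\alpha}$.

By \eqref{eq:mass} and \eqref{eq:harnack}, the measures $u_j^{q+1}\dd x$ are
locally bounded in $\R^n\setminus\{0\}$, so we may assume that they converge. Let
$S$ be the set of atoms of the limit with mass at least $\varepsilon_0$. It is
locally finite in $\R^n\setminus\{0\}$. By Lemma~\ref{lem:selection}, $u_j$ is
locally bounded outside $S\cup\{0\}$, so $G_j$ satisfies a uniform Harnack
inequality there. Since the complement of $S\cup\{0\}$ is connected and
$v_\infty\not\equiv0$, we conclude that $F\subset S\cup\{0\}$.

The flux of $Y_0$ for $G_j$ through a sphere $\partial W_\rho$ disjoint from $F$
equals $\mu_j^{-p}\cP_0(u)$. It has a finite limit, so $\cP_0(u)=0$.

If $F$ contains a point $z\ne0$, then $\cP_z(G_j)=0$. Hence $\cP_z(G)=0$ and
Lemma~\ref{lem:pole} applies. If $F=\{0\}$, then $\cP_0(G)=0$. In this case
either Lemma~\ref{lem:pole} applies at the origin, or $G$ is bounded near the
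origin. In the latter case $G$ is a positive entire $H$-harmonic function, and
so $G\equiv1$.
\end{proof}

\begin{proposition}\label{prop:two-sided}
If the origin is not removable for a solution $u\ge0$ of \eqref{eq:main}, then
there are $c,C>0$ such that
\begin{equation}\label{eq:two-sided}
 c\|x\|^{-\alpha}\le u(x)\le C\|x\|^{-\alpha}
\end{equation}
in $B_{1/2}\setminus\{0\}$.
\end{proposition}

\begin{proof}
Estimates \eqref{eq:harnack} and \eqref{eq:m} give, for small $x$,
\begin{equation}\label{eq:upper-from-lower}
 \|x\|^\alpha u(x)\le C\mu(\|x\|)^{1-p}.
\end{equation}
It therefore suffices to show that $\liminf_{r\to0}\mu(r)=0$ implies
$\|x\|^\alpha u(x)\to0$, because Lemma~\ref{lem:small} then removes the
singularity.

For $\delta>0$ we argue as in~\cite[Proposition~3.2]{XY}. Put
$M(r)=r^\alpha\max_{\partial W_r}u$. By \eqref{eq:upper}, Harnack's inequality
holds uniformly on annuli, so $M(r_j)\to0$ for some $r_j\to0$. Suppose that
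$0<\varepsilon<\min\{\varepsilon_*,\limsup_{r\to0}M(r)\}$. Let $R_j$ be the
smallest radius above $r_j$ with $M(R_j)=\varepsilon$. Then $R_j\to0$, and
$R_j/r_j\to\infty$ by Harnack's inequality. A limit of $u_{R_j}$ is a nonzero
solution in $\R^n\setminus\{0\}$ that is at most $\varepsilon\|x\|^{-\alpha}$ in
$W_1$. By Lemma~\ref{lem:small} it is an entire solution, which is impossible.
Hence $M(r)\to0$.

Now let $\delta=0$. In Lemma~\ref{lem:neck}, the ratio $\mu(r_j\rho)/\mu(r_j)$
converges to
\[
 \phi(\rho)=\rho^\alpha\qquad\text{or}\qquad
 \phi(\rho)=k\rho^\alpha\bigl(\rho+\|-z\|\bigr)^{-b}.
\]
In both cases $\log\phi$ is a concave function of $\log\rho$ that is constant on
no interval. Hence $\min\{\phi(1/2),\phi(2)\}<\phi(1)$. Writing
$a_i=\mu(2^{-i})$, we deduce that there are $\varepsilon>0$ and $i_0$ such that
\[
 i\ge i_0,\quad a_i<\varepsilon\qquad\Longrightarrow\qquad
 \min\{a_{i-1},a_{i+1}\}<a_i .
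\]
By \eqref{eq:m}, $\liminf a_i=0$. Take the first $i>i_0$ with
$a_i<\min\{\varepsilon,a_{i_0}\}$. Then $a_i<a_{i-1}$, so $a_{i+1}<a_i$. By
induction the sequence decreases from this index on, and it tends to zero.

Every profile $\phi$ obtained along dyadic radii therefore satisfies
$\phi(2^l)\ge1$ for all integers $l\ge0$. Since $\alpha<b$, this excludes the
second form of $\phi$. Thus $u(2^{-i}\,\cdot)/m(2^{-i})\to1$ locally uniformly
in $\R^n\setminus\{0\}$, and $\|x\|^\alpha u(x)\to0$.
\end{proof}

\section{A monotonicity formula on level sets}\label{sec:monotone}
In this section $D$ is either $B_{1/2}$ or $\R^n$, and $u$ is a solution
satisfying \eqref{eq:two-sided} in $D\setminus\{0\}$. We set $u(0)=\infty$. Let
$s_0=\max_{\partial D}u$ in the first case and $s_0=0$ in the second. For $s>s_0$
the open set $\Omega_s=\{x\in D:u>s\}$ is compactly contained in $D$.

Put $h=H(-\nabla u)$. On the open set $\{h>0\}$ define
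\[
 \nu=\nabla H(-\nabla u),\qquad\kappa=\diver\nu .
\]
Then $\|\nu\|=1$ and $\nabla u\cdot\nu=-h$. Since $\nabla h=-D^2u\,\nu$, the
equation $\diver(h^{p-1}\nu)=u^q$ becomes
\begin{equation}\label{eq:normal}
 -(p-1)h^{p-2}D^2u(\nu,\nu)+\kappa h^{p-1}=u^q .
\end{equation}
The set $\Gamma_s=\{u=s,\ h>0\}$ is a smooth hypersurface with Euclidean normal
$\nn=-\nabla u/|\nabla u|$. We give it the measure
$\mathrm d\sigma=H(\nn)\dd\mathcal H^{n-1}$. The coarea formula reads
\begin{equation}\label{eq:coarea}
 \int_{s_0}^\infty\!\int_{\Gamma_s}f\dd\sigma\dd s=\int_{\{u>s_0,\ h>0\}}fh\dd x .
\end{equation}
The matrix $D\nu=-D^2H(-\nabla u)D^2u$ takes values in the tangent space of
$\Gamma_s$. Its restriction to that space is diagonalizable, with real
eigenvalues $\kappa_1,\dots,\kappa_{n-1}$ whose sum is $\kappa$. These are the
anisotropic principal curvatures. They all equal $1/r$ on $\partial W_r(z)$.

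For $x\in\Omega_s$, let $d(x,s)$ be the largest $r$ with $W_r(x)\subset\Omega_s$.
A \emph{contact point} of $(x,s)$ is a point $y$ with $u(y)=s$ and
$\|y-x\|=d(x,s)$. By Hopf's lemma and the Lagrange condition, every contact point
satisfies
\begin{equation}\label{eq:contact}
 y\in\Gamma_s,\qquad y=x+d(x,s)\,\nu(y).
\end{equation}
Thus critical points of $u$ are never contact points. The function $d(\cdot,s)$
is Lipschitz, and where it is differentiable its gradient determines the
direction of $y-x$. So almost every $x$ has a unique contact point $\pi_s(x)$. We
write $h_s(x)=h(\pi_s(x))$ and $\kappa_s(x)=\kappa(\pi_s(x))$.

\begin{lemma}\label{lem:ode}
Let $k>0$. For almost every $x\in\Omega_{s_0}$, the function $s\mapsto h_s(x)^k$
has locally bounded variation in $(s_0,u(x))$ and satisfies
\begin{equation}\label{eq:ode}
 -\partial_sh_s^k\ge\frac k{p-1}\bigl(s^qh_s^{k-p}-\kappa_sh_s^{k-1}\bigr)
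\end{equation}
in the sense of distributions. Moreover, $h_s(x)\to h(x)$ as $s\uparrow u(x)$.
\end{lemma}

\begin{proof}
Fix $x\ne0$ such that $\pi_s(x)$ is defined for almost every $s$, and write
$d(s)=d(x,s)$. Let $y$ be a contact point of $(x,s)$. By \eqref{eq:contact}, the
function $t\mapsto u(x+t\nu(y))$ takes the value $s$ at $t=d(s)$, with derivative
$-h(y)<0$. Let $\tau_y$ be its local inverse. By the definition of $d$, we have
$d\le\tau_y$ near $s$, with equality at $s$. By \eqref{eq:normal},
\begin{equation}\label{eq:support}
 \tau_y'(s)=-\frac1{h(y)},\qquad
 \tau_y''(s)=\frac{D^2u(\nu,\nu)}{h^3}(y)
 =-\frac{s^q-\kappa(y)h(y)^{p-1}}{(p-1)h(y)^{p+1}} .
\end{equation}
These upper supports show that $d$ is upper semicontinuous. It is lower
semicontinuous because $u$ is continuous. Hence, as $s$ ranges over a compact
subinterval of $(s_0,u(x))$, the contact points form a compact subset of
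$\{h>0\}$. The numbers in \eqref{eq:support} are then bounded, so $d$ is locally
semiconcave.

Consequently $d'=-1/h_s$ and $d''\le\tau_{\pi_s(x)}''(s)$ almost everywhere, and
the singular part of the measure $d''$ is nonpositive. The quantity
$h_s^k=(-d')^{-k}$ is a smooth increasing function of $d'$. The chain rule for
functions of bounded variation gives
$\partial_sh_s^k\le kh_s^{k+1}\tau_{\pi_s(x)}''(s)$, which is \eqref{eq:ode}.

Finally, $d(s)\to0$ as $s\uparrow u(x)$, since $x$ is not a local minimum of $u$.
Thus $\pi_s(x)\to x$.
\end{proof}

We now average over the center. For $y\in\Gamma_s$, let $\ell(y)$ be the largest
$t$ with $W_t(y-t\nu(y))\subset\Omega_s$. These balls increase with $t$. Since
$u$ has no local minimum, $\ell$ is upper semicontinuous on $\{u>s_0,\ h>0\}$.
Comparing second fundamental forms at $y$ gives $\ell\kappa_i\le1$ for every $i$.
Define
\begin{equation}\label{eq:Theta}
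 \Theta(y)=\frac{n-1}n-\kappa_+(y)\int_0^{\ell(y)}\prod_{i=1}^{n-1}\bigl(1-t\kappa_i(y)\bigr)\dd t ,
\end{equation}
where $\kappa_+=\max\{\kappa,0\}$.

\begin{lemma}\label{lem:HK}
We have $\Theta\ge0$, and $\Theta(y)=0$ only if $\kappa_i(y)=1/\ell(y)$ for
every $i$. For every Borel function $f\ge0$ on $\Gamma_s$,
\begin{equation}\label{eq:HK}
 \int_{\Omega_s}(\kappa_+f)(\pi_s(x))\dd x
 =\int_{\Gamma_s}\Bigl(\frac{n-1}n-\Theta\Bigr)f\dd\sigma .
\end{equation}
\end{lemma}

\begin{proof}
If $\kappa\le0$, then $\Theta=(n-1)/n$. If $\kappa>0$, then
$\ell\le1/\max_i\kappa_i\le(n-1)/\kappa$, and the arithmetic--geometric mean
inequality gives
\[
 \kappa\int_0^\ell\prod_i(1-t\kappa_i)\dd t
 \le\kappa\int_0^{(n-1)/\kappa}\Bigl(1-\frac{t\kappa}{n-1}\Bigr)^{n-1}\dd t=\frac{n-1}n .
\]
Equality requires $\ell=(n-1)/\kappa$, and then all $\kappa_i$ equal $1/\ell$.

By \eqref{eq:contact}, the map $(y,t)\mapsto y-t\nu(y)$ sends
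$\{y\in\Gamma_s,\ 0<t\le\ell(y)\}$ onto $\Omega_s$. The preimages of $x$
correspond to its contact points, so almost every $x$ has exactly one. Since
$\nu\cdot\nn=H(\nn)$, the Jacobian with respect to $\mathrm d\sigma\dd t$ is
$\prod_i(1-t\kappa_i)$. The area formula gives \eqref{eq:HK}.
\end{proof}

The next proposition, together with Proposition~\ref{prop:two-sided}, proves
Theorem~\ref{thm:monotone}.

\begin{proposition}\label{prop:monotone}
In the sense of distributions on $(s_0,\infty)$, the function \eqref{eq:M}
satisfies $-s\cM'(s)\ge\mathcal R(s)$, where
\begin{equation}\label{eq:R}
 \mathcal R(s)=\frac\delta\alpha s^{n/\alpha}\int_{\Omega_s}(Z_s-1)\bigl(1-Z_s^{\theta-1}\bigr)\dd x
 +\frac{p'\beta}\alpha s^{\beta/\alpha}\int_{\Gamma_s}\Theta h^{p-1}\dd\sigma .
\end{equation}
Both integrands are nonnegative.
\end{proposition}

\begin{proof}
Put $\Phi_k(s)=\int_{\Omega_s}h_s^k\dd x$. For $k\ge0$ this function is locally
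bounded. Let $k>0$ and $0\le\psi\in C_c^\infty(s_0,\infty)$. Multiply
\eqref{eq:ode} by $\psi$, replace $\kappa$ by $\kappa_+$, and integrate up to
$u(x)$. We obtain
\[
 \int_{s_0}^{u(x)}\Bigl(\psi'h_s^k+\frac k{p-1}\psi\,(\kappa_s)_+h_s^{k-1}\Bigr)\dd s
 \ge\psi(u(x))h(x)^k+\frac k{p-1}\int_{s_0}^{u(x)}\psi\,s^qh_s^{k-p}\dd s .
\]
Integrate in $x$. By \eqref{eq:HK} and \eqref{eq:coarea}, the curvature term
becomes $\frac k{p-1}\int\psi(u)(\frac{n-1}n-\Theta)h^k\dd x$, which is finite.
Hence
\begin{equation}\label{eq:moments}
 \int\psi'\Phi_k\dd s\ge
 \int_{\{h>0\}}\psi(u)h^k\Bigl(1-\frac{k(n-1)}{n(p-1)}+\frac{k\Theta}{p-1}\Bigr)\dd x
 +\frac k{p-1}\int\psi\,s^q\Phi_{k-p}\dd s .
\end{equation}
We use this for two values of $k$. It is convenient to pass to the scale
invariant quantities
\[
 \cZ_a(s)=s^{n/\alpha}\int_{\Omega_s}Z_s^a\dd x,\qquad
 J(s)=s^{\beta/\alpha}\int_{\Omega_s}(u^q-s^q)\dd x .
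\]
Then
\begin{equation}\label{eq:conversion}
 \Phi_{ap}=(\alpha/\beta)^as^{a(q+1)-n/\alpha}\cZ_a,\qquad
 sJ'=\frac\beta\alpha J-q\cZ_0 .
\end{equation}

First take $k=\theta p=n(p-1)/(n-1)$. The constant in the first integral on the
right of \eqref{eq:moments} vanishes. Dropping $\Theta$, we get
$-\Phi_{\theta p}'\ge\frac n{n-1}s^q\Phi_{(\theta-1)p}$. Since
$\theta(q+1)-n/\alpha=-n\beta/((n-1)\alpha)$, this says that
\begin{equation}\label{eq:first}
 -s\cZ_\theta'\ge\frac{n\beta}{(n-1)\alpha}\bigl(\cZ_{\theta-1}-\cZ_\theta\bigr).
\end{equation}

Next take $k=p$, for which that constant is $-b/n$. Test the equation with
$\Psi(u)$, where $\Psi(t)=\int_0^t\psi$. This is allowed because $\Psi(u)$ is
constant near the origin and the equation has no point mass there. It gives
\[
 \int\psi(u)h^p\dd x=\int\psi(s)\int_{\Omega_s}u^q\dd x\dd s .
\]
Therefore
\begin{equation}\label{eq:Phip}
 -\Phi_p'\ge p's^q|\Omega_s|-\frac bn\int_{\Omega_s}u^q\dd x
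 +p'\int_{\Gamma_s}\Theta h^{p-1}\dd\sigma .
\end{equation}
Let $\mathcal R_2$ denote the second term of \eqref{eq:R}. Multiplying
\eqref{eq:Phip} by $\frac\beta\alpha s^{\beta/\alpha}$ and using
\eqref{eq:conversion}, we find
\[
 -s\cZ_1'\ge\frac\delta\alpha\cZ_1+\frac{p'\beta}\alpha\cZ_0
 -\frac{b\beta}{n\alpha}(J+\cZ_0)+\mathcal R_2 .
\]
Now add $\frac bnsJ'$. The terms containing $J$ cancel. Since
$\beta+\alpha q=n$ and $p'\beta-b=-\delta$, we are left with
\begin{equation}\label{eq:second}
 -s\Bigl(\cZ_1-\frac bnJ\Bigr)'\ge\frac\delta\alpha(\cZ_1-\cZ_0)+\mathcal R_2 .
\end{equation}

Finally, $\cM=\cZ_1-\frac bnJ+\frac{(n-1)\delta}{n\beta}\cZ_\theta$. Add
$\frac{(n-1)\delta}{n\beta}$ times \eqref{eq:first} to \eqref{eq:second}, and use
\[
 Z-1+Z^{\theta-1}-Z^\theta=(Z-1)\bigl(1-Z^{\theta-1}\bigr).
\]
The product is nonnegative because $\theta<1$.
\end{proof}

\section{Classification of the limiting solutions}\label{sec:rigidity}
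We first apply the monotonicity formula to solutions in the punctured space. A
subscript indicates the solution with which a quantity is formed.

\begin{proposition}\label{prop:rigidity}
Let $U$ solve $-\Lap U=U^q$ and satisfy \eqref{eq:two-sided} in
$\R^n\setminus\{0\}$. Then $U$ is radial and $-U'$ is comparable to
$r^{-\alpha-1}$. If $\delta>0$, then $U=K\|x\|^{-\alpha}$.
\end{proposition}

\begin{proof}
By \eqref{eq:two-sided} and \eqref{eq:gradient}, $Z_s\le C$ and $\cM_U$ is
bounded. By Proposition~\ref{prop:monotone}, $\cM_U$ agrees almost everywhere
with a nonincreasing function. Denoting its limits by $\cM_0$ and $\cM_\infty$,
we have
\begin{equation}\label{eq:total}
 \int_0^\infty\mathcal R_U(s)\frac{\mathrm ds}s\le\cM_0-\cM_\infty<\infty .
\end{equation}
Both $\cM$ and $\mathcal R$ are scale invariant: $\cM_{U_r}(s)=\cM_U(r^{-\alpha}s)$,
and similarly for $\mathcal R$.

\smallskip\noindent
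\textit{Step 1. Limits at the origin and at infinity have no dissipation.}
Let $r_j\to0$ or $r_j\to\infty$, and suppose that $U_j=U_{r_j}\to V$ in
$C^1_\loc(\R^n\setminus\{0\})$. Let $s<V(x)$. Then $d_{U_j}(x,s)\to d_V(x,s)$.
Indeed, $V>s$ on every smaller closed ball, while $V<s$ just beyond a contact
point. Thus contact points of $U_j$ accumulate only at contact points of $V$, and
$Z_{s,U_j}(x)\to Z_{s,V}(x)$ for almost every $x$.

Near a point $y$ with $\nabla V(y)\ne0$ the convergence is in $C^2$. Let
$y_j\to y$. A limit of the balls defining $\ell_{U_j}(y_j)$ is a ball in which
$V\ge V(y)$, and hence $V>V(y)$. So $\limsup\ell_{U_j}(y_j)\le\ell_V(y)$, and
\eqref{eq:Theta} gives
\begin{equation}\label{eq:lsc}
 \liminf_{j\to\infty}\Theta_{U_j}(y_j)\ge\Theta_V(y).
\end{equation}
The same argument with $U_j=V$ shows that $\Theta_V$ is lower semicontinuous.

By \eqref{eq:total}, $\int_{s_1}^{s_2}\mathcal R_{U_j}\dd s/s\to0$ for fixed
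$0<s_1<s_2$. Write the term containing $\Theta$ as a volume integral by
\eqref{eq:coarea}. Fatou's lemma then gives $\mathcal R_V=0$ almost everywhere.

\smallskip\noindent
\textit{Step 2. A solution without dissipation is radial.}
Let $V$ satisfy the hypotheses of the proposition and $\mathcal R_V=0$ almost
everywhere. Since $\Theta$ is nonnegative and lower semicontinuous, it vanishes
everywhere in $\{h>0\}$. By Lemma~\ref{lem:HK}, $\ell=(n-1)/\kappa$ is smooth
there, and $D\nu=\ell^{-1}I$ on the tangent spaces of $\Gamma_s$.

Put $z(y)=y-\ell(y)\nu(y)$. Along a regular curve $y(t)$ in $\Gamma_s$ we have
$\nu'=y'/\ell\ne0$ and $z'=-\ell'\nu$. Suppose that $\ell'>0$ on $[t_1,t_2]$. Then
\[
 y(t_1)-z(t_2)=\ell(t_1)\nu(t_1)+\int_{t_1}^{t_2}\ell'\nu\dd t .
\]
Since $\nu$ is not constant and $W_1$ is strictly convex, the gauge of this
vector is less than $\ell(t_2)$. Hence
$y(t_1)\in W_{\ell(t_2)}(z(t_2))\subset\Omega_s$, which is impossible. Thus
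$\ell$ and $z$ are constant on each component of $\Gamma_s$.

Such a component is an open subset of the boundary of a Wulff ball contained in
$\Omega_s$. By Hopf's lemma it is also closed, so it is the whole boundary. We
apply this to a contact point of $(0,s)$. It follows that the component of
$\Omega_s$ containing the origin is a Wulff ball $W_{R(s)}(z(s))$, and that $h>0$
on its boundary $S_s$. By the implicit function theorem, $R$ and $z$ are smooth
in $s$.

We claim that $z'=0$. The flux of the tensor $T$ through $S_s$ equals its flux
through large spheres $\partial B_\rho$. That flux is $O(\rho^{-1-\delta})$, so
it is zero. On $S_s$ we have
$T\nn=-\bigl(h^p/p'+s^{q+1}/(q+1)\bigr)\nn$. With $\xi=\nn/H(\nn)$, we obtain
\begin{equation}\label{eq:force}
 \int_{S_s}\xi\dd\sigma=0,\qquad\int_{S_s}h^p\xi\dd\sigma=0 .
\end{equation}
Differentiating $V(z(s)+R(s)\omega)=s$ for $\|\omega\|=1$ gives
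$1/h=-R'-z'\cdot\xi$. Integration over $S_s$ shows that $R'<0$. The product
$\bigl(h^p-|R'|^{-p}\bigr)\,z'\cdot\xi$ is therefore positive wherever
$z'\cdot\xi\ne0$. By \eqref{eq:force} its integral vanishes, so $z'=0$.

By \eqref{eq:two-sided}, the balls shrink to the origin as $s\to\infty$ and
exhaust $\R^n$ as $s\to0$. Hence $z=0$ and $V$ is radial and decreasing. The
identity $r^{n-1}|V'|^{p-1}=\int_0^r\rho^{n-1}V^q\dd\rho$ shows that $|V'|$ is
comparable to $r^{-\alpha-1}$. If $\delta>0$, the first term of \eqref{eq:R} also
vanishes, so $|V'|^p=(\alpha/\beta)V^{q+1}$. Since $V(0)=\infty$, this gives
$V=Kr^{-\alpha}$.

\smallskip\noindent
\textit{Step 3. The two limits of $\cM_U$ coincide.}
Let $V$ be a limit as in Step~1. By Step~2 its level sets have measure zero, so
dominated convergence gives $\cM_{U_j}(s)\to\cM_V(s)$. Thus $\cM_V=\cM_\infty$ if
$r_j\to0$, and $\cM_V=\cM_0$ if $r_j\to\infty$.

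If $\delta>0$, then $V=Kr^{-\alpha}$ in both cases, so $\cM_0=\cM_\infty$. If
$\delta=0$, we evaluate \eqref{eq:M} at $s=V(r)$, using
$\int_{\Omega_s}V^q\dd x=n|W_1|r^{n-1}|V'|^{p-1}$. By \eqref{eq:radialP},
\[
 \cM_V=|W_1|\Bigl(r^n|V'|^p-b\,r^{n-1}V|V'|^{p-1}+\frac bnr^nV^{q+1}\Bigr)
 =\frac{p'}n\cP_0(V)=\frac{p'}n\cP_0(U).
\]
Again $\cM_0=\cM_\infty$. By \eqref{eq:total}, $\mathcal R_U=0$ almost
everywhere, and Step~2 applies to $U$ itself.
\end{proof}

To obtain a single profile and a rate, we study the linearized operator, as
in~\cite{KMPS}. Write $x=r\omega$ with $\omega\in\partial W_1$, so that
$\mathrm dx=r^{n-1}\dd r\dd\sigma$. Let $\xi=\nn/H(\nn)$, and let $-\Delta_W$ be
the self-adjoint elliptic operator in $L^2(\partial W_1,\sigma)$ with quadratic
form
\[
 \int_{\partial W_1}D^2H(\xi)\nabla\varphi\cdot\nabla\varphi\dd\sigma .
\]
Up to the factor $n-1$, this is the Hilbert--Brunn--Minkowski operator of $W_1$.
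We use Hilbert's theorem, which is the infinitesimal form of the Brunn--Minkowski
inequality: \emph{on functions of mean zero, every eigenvalue of $-\Delta_W$ is
at least $n-1$}. See~\cite[Section~5]{KM}.

Let $U$ be radial with $U'<0$. Then
$DA(-\nabla U)=|U'|^{p-2}\bigl((p-1)\omega\otimes\omega+D^2H(\xi)\bigr)$ and
$D^2H(\xi)\xi=0$. Hence the linearization of $\mathcal N(u)=\Lap u+u^q$ at $U$ is
\begin{equation}\label{eq:linearized}
 \mathcal L_Uw=(p-1)r^{1-n}\bigl(r^{n-1}|U'|^{p-2}w_r\bigr)_r
 +\frac{|U'|^{p-2}}{r^2}\Delta_Ww+qU^{q-1}w .
\end{equation}

\begin{lemma}\label{lem:jacobi}
Let $U$ be as in Proposition~\ref{prop:rigidity}. Suppose that
$\mathcal L_Uw=0$ and $|w|\le Cr^{-\alpha}$ in $\R^n\setminus\{0\}$, and that $w$
has mean zero on every $\partial W_r$. Then $w=0$.
\end{lemma}

\begin{proof}
Project $w$ onto an eigenfunction of $-\Delta_W$ with eigenvalue
$\lambda\ge n-1$, and write the coefficient as $U'\psi$. Then $|\psi|\le Cr$.
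Differentiating the radial equation shows that $U'$ solves the projected equation
with eigenvalue $n-1$. Hence
\[
 (p-1)\bigl(r^{n-1}|U'|^p\psi'\bigr)'=(\lambda-n+1)\,r^{n-3}|U'|^p\psi .
\]
Suppose that $\psi\not\equiv0$. Since $\psi(0+)=0$, after a change of sign there
is a point where $\psi>0$ and $\psi'>0$. Beyond that point $r^{n-1}|U'|^p\psi'$
is nondecreasing. This gives $\psi'\ge cr^{1+\delta}$ for large $r$, contrary to
$|\psi|\le Cr$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let the origin be nonremovable. By Propositions~\ref{prop:two-sided}
and~\ref{prop:rigidity}, every sequence $r_j\to0$ has a subsequence along which
$u_{r_j}$ converges to a radial solution $U$ with $U'<0$. Since $\nabla U\ne0$,
the convergence is in $C^\infty_\loc(\R^n\setminus\{0\})$. Thus, on each fixed
annulus and for small $r$, the functions $u_r$ are bounded in every $C^l$ and
their gradients are bounded away from zero.

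\smallskip\noindent
\textit{Step 1. The nonradial part decays like a power.}
Let a bar denote the mean over $\partial W_r$ with respect to $\sigma$. Put
$w=u-\bar u$ and $\Xi(r)=r^\alpha\max_{\partial W_r}|w|$. Then $\Xi(r)\to0$.
Taylor's formula gives $0=\mathcal N(\bar u)+\mathcal L_{\bar u}w+\mathcal Q$,
with a quadratic remainder $\mathcal Q$. The first term is radial, and the second
has mean zero by \eqref{eq:linearized}. Therefore
\begin{equation}\label{eq:split}
 \mathcal N(\bar u)=-\overline{\mathcal Q},\qquad
 \mathcal L_{\bar u}w=\overline{\mathcal Q}-\mathcal Q .
\end{equation}
After rescaling to a fixed annulus, interpolation with the $C^{12}$ bound gives
\begin{equation}\label{eq:remainder}
 \|\mathcal Q\|_{C^1}\le C\|w\|_{C^3}^2\le C\|w\|_{C^0}^{3/2}.
\end{equation}

We claim that, for some $\Lambda>1$ and all small $r$,
\[
 \Xi(r)\le\tfrac12\sup\{\Xi(\rho):r/\Lambda\le\rho\le\Lambda r\}.
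\]
Otherwise the inequality fails with $\Lambda=j$ at some $r_j<j^{-2}$. The
functions $r_j^\alpha w(r_j\,\cdot)/\Xi(r_j)$ are then bounded by
$2\|x\|^{-\alpha}$ for $1/j\le\|x\|\le j$. By \eqref{eq:split},
\eqref{eq:remainder} and the Schauder estimates, a subsequence converges to a
nonzero function satisfying the hypotheses of Lemma~\ref{lem:jacobi}. This
contradiction proves the claim. It follows that
$\sup_{\rho\le r}\Xi(\rho)\le\frac12\sup_{\rho\le\Lambda r}\Xi(\rho)$, and so
$\Xi(r)=O(r^\gamma)$ for some $\gamma>0$.

\smallskip\noindent
\textit{Step 2. The radial part converges to one orbit.}
Put $t=-\log r$, $y=r^\alpha\bar u$ and $\zeta=(r^{\alpha+1}|\bar u'|)^{p-1}$. For
large $t$, the point $\mathbf y=(y,\zeta)$ stays in a compact subset of
$(0,\infty)^2$. By \eqref{eq:split} and \eqref{eq:remainder},
\begin{equation}\label{eq:system}
 y_t=\zeta^{1/(p-1)}-\alpha y,\qquad\zeta_t=\beta\zeta-y^q+O(e^{-\gamma t}).
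\end{equation}
The unperturbed system has exactly one equilibrium in the open quadrant, namely
$(K,(\alpha K)^{p-1})$. The linearization there has trace $-\delta$ and
determinant $\alpha\beta\bigl(\frac q{p-1}-1\bigr)>0$.

If $\delta>0$, then $\mathbf y(t)$ tends to the equilibrium by
Proposition~\ref{prop:rigidity}. Both eigenvalues have negative real part, so the
convergence is exponential.

If $\delta=0$, the unperturbed system is Hamiltonian, with
\[
 \mathcal E(y,\zeta)=\frac{\zeta^{p'}}{p'}-\alpha y\zeta+\frac{y^{q+1}}{q+1},
\]
and the equilibrium is a nondegenerate minimum of $\mathcal E$. By
\eqref{eq:system}, $\mathcal E(\mathbf y(t))$ converges. The limit set
$\mathcal O$ of $\mathbf y$ is a compact connected invariant subset of a level
set of $\mathcal E$. It is therefore the equilibrium or a closed orbit.

Let $\varphi_t$ be the flow. On $\mathcal O$ we have $|D\varphi_t|\le C(1+|t|)$.
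Indeed, the eigenvalues at the equilibrium are purely imaginary, and both Floquet
multipliers of a closed orbit equal $1$. So we can fix $T>0$ such that
$|D\varphi_{-T}|\le e^{\gamma T/2}$ on an invariant neighborhood of $\mathcal O$.
By \eqref{eq:system}, the points $\mathbf y_k=\mathbf y(kT)$ satisfy
$|\varphi_{-T}(\mathbf y_{k+1})-\mathbf y_k|\le Ce^{-\gamma kT}$. Hence, for large
$k$ and $0\le l\le k$,
\[
 \bigl|\varphi_{(l-k-1)T}(\mathbf y_{k+1})-\varphi_{(l-k)T}(\mathbf y_k)\bigr|
 \le Ce^{\gamma(k-l)T/2}e^{-\gamma kT}.
\]
Taking $l=0$ shows that $\varphi_{-kT}(\mathbf y_k)$ converges to a point
$\mathbf y_*\in\mathcal O$. Summing over $k\ge l$ gives
$|\mathbf y_l-\varphi_{lT}(\mathbf y_*)|\le Ce^{-\gamma lT}$ for large $l$. Thus
$\mathbf y(t)-\varphi_t(\mathbf y_*)=O(e^{-\gamma t})$, and the orbit of
$\mathbf y_*$ defines a Fowler solution $U_*$.

In both cases $u-U_*=O(|x|^{\gamma-\alpha})$ after decreasing $\gamma$. The
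estimate for the gradient in \eqref{eq:rate} follows by interpolation, with a
smaller $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
(i) Let $U_*$ be the Fowler solution given by Theorem~\ref{thm:main}. By
\eqref{eq:rate} and \eqref{eq:radialP},
$\cP_0(U)=\cP_0(U_*)=n|W_1|\mathcal E$. At a minimum of its profile $y$ we have
$\zeta=(\alpha y)^{p-1}$ and $y^q\le\alpha\zeta$. Hence
\[
 \mathcal E\le\alpha y\zeta\Bigl(\frac1{q+1}-\frac1p\Bigr)<0 .
\]
By Lemma~\ref{lem:neck}, $\mu(r)$ is therefore bounded away from zero as
$r\to\infty$. Estimate \eqref{eq:upper-from-lower} now holds for all $x\ne0$ and
gives \eqref{eq:two-sided} in $\R^n\setminus\{0\}$. By
Proposition~\ref{prop:rigidity}, $U$ is radial, and its orbit stays in a compact
subset of $(0,\infty)^2$. Such an orbit is closed or stationary.

(ii) For the unit sphere this is Proposition~\ref{prop:rigidity}. Otherwise the
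theorems of Myers and Cheng give $\operatorname{diam}\Sigma<\pi$. A minimizing
geodesic of the completed cone can then contain the vertex only as an endpoint.
The cone has nonnegative Ricci curvature. We repeat Section~\ref{sec:monotone}
with geodesic balls, $h=|\nabla U|$ and $\nu=-\nabla U/h$.

Lemma~\ref{lem:ode} holds with the same proof, the segment from $x$ to $y$ being
replaced by the minimizing geodesic. For $y\in\Gamma_s$, let $\ell(y)$ be the
supremum of the times up to which $t\mapsto\exp_y(-t\nu)$ avoids the vertex and
minimizes the distance to $\{U\le s\}$. In \eqref{eq:Theta}, replace the product
by the Jacobian $j(y,t)$ of the normal exponential map. The mean curvature
$\kappa^t=-\partial_t\log j$ and the second fundamental form $\mathrm{II}^t$ of
the parallel hypersurfaces satisfy
\begin{equation}\label{eq:riccati}
 \partial_t\kappa^t=|\mathrm{II}^t|^2+\Ric(\nu,\nu)\ge\frac{(\kappa^t)^2}{n-1}.
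\end{equation}
It follows that $t\kappa\le n-1$ and $j\le(1-t\kappa/(n-1))^{n-1}$ for $t<\ell$.
Hence $\Theta\ge0$ and \eqref{eq:HK} holds, and so does
Proposition~\ref{prop:monotone}.

Steps~1 and~3 of the proof of Proposition~\ref{prop:rigidity} use only the
dilations of the cone and the stability of minimizing segments under limits. They
carry over, with $r\partial_r$ in place of $x$ in the Pohozaev invariant and
$|\Sigma|/n$ in place of $|W_1|$. It remains to replace Step~2.

If $\Theta\equiv0$, then $\ell=(n-1)/\kappa$ and equality holds in
\eqref{eq:riccati}. Thus $\Gamma_s$ and its parallel hypersurfaces are umbilic,
and $\Ric(\nu,\nu)=0$. Since $\Ric\ge0$, we have $\Ric(\nu,\cdot)=0$. As $n\ge3$,
the Codazzi equation shows that $\kappa$, and hence $\ell$, is constant on each
component of $\Gamma_s$. The map $y\mapsto\exp_y(-t\nu)$ multiplies lengths by
$1-t/\ell$. So all normal geodesics from one component end at the same point at
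time $\ell$.

Let $R(s)$ be the distance from the vertex to $\{U\le s\}$, and let $y$ realize
it. The normal geodesic from $y$ is radial, so $\ell(y)=R(s)$ and its endpoint is
the vertex. The component of $\Gamma_s$ through $y$ therefore lies in
$\{r=R(s)\}$. It is open in that set, and closed by Hopf's lemma. Hence $U=s$ on
$\{r=R(s)\}$. Since $R$ is continuous and takes every positive value, $U$ depends
only on $r$. When $\delta>0$, the first term of \eqref{eq:R} gives
$U=Kr^{-\alpha}$ as before.

(iii) Write the metric as $\phi^{4/(n-2)}(\mathrm dt^2+g)$, with $\phi$ periodic
in $t$. Its scalar curvature is positive, because that of the product is. The cone
is Ricci flat, and its metric equals $r^2(\mathrm dt^2+g)$ for $t=\log r$. Hence a
constant multiple of $r^{-(n-2)/2}\phi(\log r,\cdot)$ solves
$-\Delta U=U^{(n+2)/(n-2)}$ on the cone. Periodicity gives the two-sided bound,
and (ii) applies with $p=2$.
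\end{proof}

\end{document}
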